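\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\ee{\mathrm{e}}
\def\cA{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\newcommand{\pd}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Ancient Ricci flows out of the Schwarzschild metric]{Classification of symmetric ancient Ricci flows out of the Schwarzschild metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that exactly two non-static symmetric ancient Ricci flows emerge from the Riemannian Schwarzschild metric. One pinches its horizon in finite time; the other is eternal and converges to the product of the cigar with Euclidean space.
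\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Ricci flow $\pd_tg=-2\Ric$ is a heat equation for Riemannian metrics. It was introduced in geometry by Hamilton \cite{Ha}, and appears in physics as the renormalization group flow of sigma models \cite{Fr}. Its stationary points are the Ricci-flat metrics. The trajectories which leave an unstable stationary point are ancient solutions, and two basic questions are how many of them there are and where they go.

The classical example of an unstable Ricci-flat metric is the Riemannian Schwarzschild metric on $M\doteqdot\R^2\times S^n$, $n\ge2$. We call a tensor on $M$ \emph{symmetric} if it is invariant under $O(2)\times O(n+1)$. A complete symmetric metric has the form
\begin{equation}\label{eq:metric}
g=ds^2+a^2d\theta^2+b^2g_{S^n}\,,
\end{equation}
where $s$ is the distance to the \emph{horizon} $\{0\}\times S^n$, the function $a(s)$ is odd with $a_s(0)=1$, and $b(s)$ is even. We write $r\doteqdot b(0)$ for the radius of the horizon. The Schwarzschild metric $\bar g$, scaled so that $a\to1$ at infinity, is determined by
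\begin{equation}\label{eq:Schwarzschild}
b_s=a\,,\quad a^2=1-(r/b)^{n-1}\,,\quad r=\tfrac{n-1}{2}\,.
\end{equation}

The linear instability of $\bar g$ was discovered, for $n=2$, by Gross, Perry and Yaffe \cite{GPY}. Headrick and Wiseman \cite{HW} studied the resulting Ricci flows numerically, inside a finite cavity. In one direction they saw the horizon collapse in finite time. In the other they saw it grow until it reached a second, larger black hole, which owes its existence to the wall of the cavity. On the complete manifold one therefore expects collapse in one direction and unending growth in the other. Takahashi \cite{Ta} constructed an ancient solution which converges to the four dimensional metric $\bar g$ as $t\to-\infty$, and Kim and Ozuche \cite{KO} proved dynamical instability for a class of Ricci-flat four-manifolds which contains it.

These theorems describe the flow while it is close to $\bar g$. As far as we know, the fate of the ancient solutions has not been determined in either direction, in any dimension. Related results are those of Hughes \cite{Hu}, who found $L^2$-small perturbations of the Taub-bolt metric which become singular, and of Mramor and Payne \cite{MP}, who constructed an eternal mean curvature flow out of the catenoid.

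We determine both fates in all dimensions, and show that there are no further symmetric solutions. All our flows are complete, have bounded curvature on compact time intervals, and are maximal with these properties. A symmetric ancient flow is said to \emph{emerge from $\bar g$} if
\begin{enumerate}
\item[(i)] $a(\cdot,t)$ and $b(\cdot,t)$ converge to the functions \eqref{eq:Schwarzschild} as $t\to-\infty$, locally smoothly in $s$, and
\item[(ii)] $b^2|\Rm|\to0$ as $s\to\infty$, uniformly in $t\le t_0$ for some $t_0$.
\end{enumerate}
No rate of convergence is assumed in either condition.

\begin{theorem}\label{thm:main}
Let $n\ge2$. Up to diffeomorphism and time translation, exactly two non-static symmetric ancient Ricci flows $g^+$ and $g^-$ emerge from $\bar g$. They have positive scalar curvature and satisfy
\[
g^\pm(t)=\bar g\pm\ee^{\l t}h+O(\ee^{3\l t/2})\;\;\text{as}\;\;t\to-\infty\,,
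\]
where $h$ is an eigentensor of the Lichnerowicz Laplacian of $\bar g$ with eigenvalue $\l>0$.
\begin{enumerate}
\item The flow $g^+$ exists for all $t\in\R$ and has uniformly bounded curvature. As $t\to\infty$, we have $r(t)/t\to2$, and $g^+(t)$, based at the horizon, converges smoothly to the product of the cigar $ds^2+\tanh^2\!s\,d\theta^2$ with $\R^n$.
\item The flow $g^-$ becomes singular at a finite time $T$, and $|\Rm|\le C/(T-t)$ near $T$. As $t\to T$, we have $r(t)^2/(T-t)\to2(n-1)$, and $(T-t)^{-1}g^-(t)$, based at the horizon, converges smoothly to the round cylinder $\R^2\times S^n$.
\end{enumerate}
\end{theorem}

The theorem is obtained by combining Propositions \ref{prop:existence}, \ref{prop:plus}, \ref{prop:minus} and \ref{prop:uniqueness}. The curvature of these solutions has no sign, and the main point is to find a substitute for one. If $a$ is used as the spatial coordinate, then the logarithmic time derivatives of $a_s$, $b/b_s$ and $b$ satisfy a cooperative parabolic system. We show that the unstable mode moves all three quantities in the same direction. They therefore stay monotone for as long as the flow exists, and this plays the role that mean convexity plays in mean curvature flow.

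To identify the singularity of $g^-$ we need a rigidity theorem for solitons, which is proved in \S\ref{sec:shrinkers}. It should be compared with the work of Angenent and Knopf \cite{AK}, who found asymptotically conical doubly warped shrinkers when the circle is replaced by a sphere of higher dimension.

\begin{theorem}\label{thm:shrinkers}
The round cylinder is the only complete symmetric gradient shrinking soliton on $\R^2\times S^n$ with $0\le a_s\le1$ and $0\le b_s\le1$.
\end{theorem}

\section{Existence}\label{sec:existence}

In this section we find the unstable mode, determine its sign, and construct the two solutions. We also obtain an expansion at $t=-\infty$, on which both later sections rely.

\subsection{The circle gauge}

Given a metric \eqref{eq:metric}, set
\begin{gather*}
p\doteqdot a_s\,,\quad y\doteqdot b_s\,,\quad z\doteqdot\frac{a_s}{a}\,,\quad w\doteqdot\frac{b_s}{b}\,,\quad v\doteqdot\frac wa\,,\\
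q\doteqdot\frac wz\,,\quad k\doteqdot\frac{n-1}{b^2}\,,\quad H\doteqdot z+nw\,.
\end{gather*}
On symmetric functions, $\Delta=\pd_s^2+H\pd_s$. We label the radial, circle and sphere directions by $1$, $2$ and $3$. The curvature operator is diagonal, with entries
\[
K_{12}=-z_s-z^2,\;\; K_{13}=-w_s-w^2,\;\; K_{23}=-zw,\;\; K_{33}=\frac{1-y^2}{b^2}\,.
\]
Write $\Box\doteqdot\pd_t-\Delta$. Under Ricci flow,
\[
\Box\log a=0\,,\quad\Box\log b=-k\,,\quad\Box(F_s)=(\Box F)_s-(z^2+nw^2)F_s
\]
for every symmetric function $F$. It follows that
\begin{align}
\Box z&=-(z^2+nw^2)z\,,&\Box w&=(2k-z^2-nw^2)w\,,\label{eq:zw}\\
\Box p&=-2zp_s-nw^2p\,,&\Box v&=2zv_s+(2k-nw^2)v\,,\label{eq:pv}
\end{align}
and
\begin{equation}\label{eq:y}
\Box y=-2wy_s-z^2y+ky(1-y^2)\,.
\end{equation}
An operator $\pd_s^2+d\,\pd_s$ for which $d-N/s$ is smooth and odd, with $N\in\mathbb N$, acts on even functions as a smooth elliptic operator on $\R^{N+1}$. This is how the maximum principle will be applied at the horizon.

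Suppose that $p$ and $v$ are positive. Then $u\doteqdot\log a$ is a coordinate away from the horizon. Given a symmetric variation $j$ of the metric, with eigenvalues $j_1,j_2,j_3$, denote by
\[
\cV(j)=(P,V,B)
\]
the variation of $(\log z,-\log w,\log b)$ \emph{at fixed $a$}. Explicitly,
\begin{equation}\label{eq:V}
\begin{aligned}
2zP&=(j_2)_s-zj_1-j_2z_s/z\,,\\
-2wV&=(j_3)_s-wj_1-j_2w_s/z\,,\\
2B&=j_3-qj_2\,.
\end{aligned}
\end{equation}
Since $j_1-j_2=O(s^2)$, these functions are smooth and even, and $P(0)=0$. Varying the identity $q=(\log b)_u$ gives
\begin{equation}\label{eq:constraint}
B_s=-w(P+V)\,.
\end{equation}
The kernel of $\cV$ consists of the Lie derivatives of $g$ along radial vector fields. Indeed, subtracting the Lie derivative along $\frac{j_2}{2z}\pd_s$ reduces to the case $j_2=0$, in which $2P=-j_1$ and $2B=j_3$.

Let $D$ denote the time derivative at fixed $a$. As $\Box u=0$, we have $\Box=D-z^2\pd_u^2$. So the \emph{velocity}
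\[
X\doteqdot\cV(-2\Ric)=D(\log z,-\log w,\log b)
\]
is given, according to \eqref{eq:zw}, by
\begin{equation}\label{eq:X}
\begin{aligned}
X_1&=z^2(z_{uu}/z-1)-nw^2\,,\\
X_2&=-z^2(w_{uu}/w-1)+nw^2-2k\,,\\
X_3&=z^2(\log b)_{uu}-k=zq_s-k\,.
\end{aligned}
\end{equation}
Define
\[
\cL\begin{pmatrix}P\\V\\B\end{pmatrix}\doteqdot
\begin{pmatrix}
2\frac{z_s}{z}P_s+2nw^2(P+V)\\[2pt]
2\frac{w_s}{w}V_s+2(2k-nw^2)P-2nw^2V+4kB\\[2pt]
2k(P+B)
\end{pmatrix}.
\]
If $|y|\le1$, then $2k\ge nw^2$, so all off-diagonal coefficients of $\cL$ are non-negative.

\begin{lemma}\label{lem:system}
Along a symmetric Ricci flow with $p,v>0$,
\begin{equation}\label{eq:system}
\Box X=\cL X+2X_1X\,.
\end{equation}
On $(M,\bar g)$, the linearized Ricci tensor of any symmetric $j$ satisfies
\begin{equation}\label{eq:linearization}
\cV(-2\Ric'(j))=(\Delta+\cL)\cV(j)\,.
\end{equation}
\end{lemma}
\begin{proof}
Vary \eqref{eq:X} at fixed $u$ in the direction $U=(P,V,B)$. The factors $z^2$ in front of the second order terms contribute
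\[
2P\,\big(X_1+nw^2,\;X_2+2k-nw^2,\;X_3+k\big)\,.
\]
The variations of $z_{uu}/z$, $-w_{uu}/w$, $w^2$ and $k$ are $P_{uu}+2z_uP_u/z$, $V_{uu}+2w_uV_u/w$, $-2w^2V$ and $-2kB$, respectively. Since $z\pd_u=\pd_s$, the variation of $X$ is
\[
z^2U_{uu}+\cL U+2PX\,.
\]
Taking $U=X$ gives \eqref{eq:system}. At $\bar g$ we have $\Ric=0$ and $z^2\pd_u^2=\Delta$, which gives \eqref{eq:linearization}.
\end{proof}

The quadratic term in \eqref{eq:system} is a scalar multiple of $X$. So, when $|y|\le 1$, the system is cooperative whatever the size and sign of $X$.

\subsection{The unstable mode}

Throughout this subsection the metric is $\bar g$ and a prime on a function denotes $\pd_s$. Ricci-flatness reads
\begin{equation}\label{eq:flat}
z'=-Hz\,,\quad w'=k-Hw\,,\quad H'=-z^2-nw^2=nk-H^2\,.
\end{equation}
In particular $q'=k/z$, and $q$ increases from $0$ to $\infty$, growing like $s^{n-1}$. It is known in the physics literature that the symmetric perturbations of $\bar g$ are governed by one scalar equation; see Kol \cite{Kol}. We need this reduction in the variables \eqref{eq:V}. Set
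\[
\cA B\doteqdot\frac1m(mB')'+\frac{2kz}{H}B\,,\quad\text{where}\quad m\doteqdot\frac{1}{ab^nH^2}\,.
\]
Note that $m'/m=H-2nk/H$, and that $m/s$ is smooth, even and positive.

\begin{lemma}\label{lem:reduction}
Let $\cV(j)=(P,V,B)$. Then $\dv j=d\tr j$ if and only if
\begin{equation}\label{eq:reduction}
P=-\frac nH(B'+wB)\,.
\end{equation}
In this case $V=B+\frac{z}{nw}P$, and the third component of $(\Delta+\cL)\cV(j)$ is $\cA B$.
\end{lemma}
\begin{proof}
By \eqref{eq:V}, \eqref{eq:flat} and \eqref{eq:constraint},
\begin{align*}
(d\tr j-\dv j)(\pd_s)&=(j_2+nj_3)'-Hj_1+zj_2+nwj_3\\
&=2(zP-nwV+nwB)\\
&=2\big(HP+n(B'+wB)\big)\,.
\end{align*}
This proves the first two claims. For the last, substitute \eqref{eq:reduction} into $\Delta B+2k(P+B)$.
\end{proof}

We denote the Lichnerowicz Laplacian of $\bar g$ by $\Delta_L$. Recall that $-2\Ric'(j)=\Delta_Lj$ when $j$ is trace-free and divergence-free.

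\begin{proposition}\label{prop:mode}
There are $\l>0$ and a trace-free, divergence-free symmetric tensor $h$, decaying exponentially with all its derivatives, such that $\Delta_Lh=\l h$. The three components of $\Phi\doteqdot\cV(h)$ are positive everywhere, except that $\Phi_1$ vanishes on the horizon.
\end{proposition}
\begin{proof}
By \eqref{eq:flat}, the function $B_0\doteqdot1-q$, which comes from rescaling $\bar g$, satisfies
\[
\cA B_0=\frac{2k}{zH}\left(nk-H^2+z^2+nw^2\right)=0\,.
\]
Its positive part is compactly supported and has zero Rayleigh quotient in $L^2(m\,ds)$, but is not smooth. Hence the top $\l$ of the spectrum of $\cA$ is positive. The lower order coefficients of $\cA$ tend to zero at infinity, so $\l$ is an eigenvalue, with a positive even eigenfunction $\phi$ satisfying $\phi'/\phi\to-\sqrt\l$.

Set $Y\doteqdot-(\phi'+w\phi)$. From $\cA\phi=\l\phi$ and \eqref{eq:flat} we obtain
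\[
\Big(\frac mbY\Big)'=\frac mb\,(k+w^2-\l)\,\phi\,.
\]
The function $k+w^2=(n-1+a^2)/b^2$ is strictly decreasing, since its derivative is $-ab^{-3}\big(n-1+(n+1)a^2\big)$. As $mY/b$ tends to zero at both ends of $(0,\infty)$, it must first increase and then decrease. Thus $Y>0$ for $s>0$.

Let $j$ be the smooth tensor with eigenvalues $(-2nY/H,\,0,\,2\phi)$. It has $B=\phi$ and satisfies \eqref{eq:reduction}. By Lemma \ref{lem:reduction}, $\cV(j)$ has the signs claimed for $\Phi$, and the linearized scalar curvature $\dv(\dv j-d\tr j)$ vanishes. So
\[
h\doteqdot-\tfrac2\l\Ric'(j)
\]
is trace-free, and hence divergence-free by the Bianchi identity. It inherits the decay of $\phi$. By \eqref{eq:linearization}, the third component of $\cV(h)$ is $\l^{-1}\cA\phi=\phi$, so $\cV(h)=\cV(j)$ by Lemma \ref{lem:reduction}. Therefore $h-j$ is a Lie derivative of $\bar g$, and $\Delta_Lh=-2\Ric'(h)=-2\Ric'(j)=\l h$.
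\end{proof}

The next lemma rules out all other unstable or neutral behaviour.

\begin{lemma}\label{lem:Liouville}
Let $E$ be a symmetric solution to $\pd_tE=\Delta_LE$ on $M\times(-\infty,0]$ with $\dv E=\frac12d\tr E$ and $|E|\le Cb^{-1/2}$. Then $E=\alpha\ee^{\l t}h$ for some $\alpha\in\R$.
\end{lemma}
\begin{proof}
We use the following observation twice: a bounded ancient solution to a heat equation with smooth time-independent drift vanishes if it tends to zero at spatial infinity uniformly in $t$. Indeed, on a fixed bounded domain the influence of the initial values decays exponentially, so the solution is bounded there by its lateral boundary values.

Applying this to $\tr E$, we find that $E$ is trace-free and divergence-free. So the third component $B$ of $\cV(E)$ satisfies $\pd_tB=\cA B$. Both $G\doteqdot B/\phi$ and $G_0\doteqdot B_0/\phi$ then solve
\[
\pd_tG=G''+(\log m\phi^2)'G'+\l G\,.
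\]
The function $m\phi^2G_0'$ tends to zero at both ends, and its derivative $-\l m\phi B_0$ is first negative and then positive. Hence $G_0'<0$ for $s>0$, and $G_0''(0)<0$. Differentiating the equation for $G$, we see that the smooth even function
\[
F\doteqdot\frac{G'}{G_0'}=\frac{B'-B\phi'/\phi}{B_0'-B_0\phi'/\phi}
\]
satisfies $\pd_tF=F''+dF'$, where $d\doteqdot\big(\log(m\phi^2G_0'^2)\big)'$ differs from $3/s$ by a smooth odd function. As $s\to\infty$, the denominator of the last fraction is asymptotic to $-\sqrt\l\,q$. The numerator is $O(qb^{-1/2})$, by \eqref{eq:V} and interior estimates for $E$. So $F\equiv0$ by the observation, and $B=\alpha\ee^{\l t}\phi$.

By Lemma \ref{lem:reduction}, $E-\alpha\ee^{\l t}h$ lies in the kernel of $\cV$, so it is the Lie derivative of $\bar g$ along some field $\xi\pd_s$. Since it is trace-free, $ab^n\xi$ is independent of $s$, and evaluating at the horizon gives $\xi=0$.
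\end{proof}

\begin{corollary}\label{cor:spectrum}
On symmetric $L^2$ tensors orthogonal to $h$, we have $\Delta_L\le0$.
\end{corollary}
\begin{proof}
Since the curvature of $\bar g$ decays, the positive spectrum of $\Delta_L$ consists of eigenvalues, and their eigentensors decay exponentially. The trace and divergence of such a tensor are $L^2$ eigensections of the non-positive operator $\Delta$ with the same positive eigenvalue, so they vanish. Now apply Lemma \ref{lem:Liouville}.
\end{proof}

\subsection{Constructing the solutions}

Let $\varrho\doteqdot\sqrt{1+\bar s^2}$, where $\bar s$ is the $\bar g$-distance to the horizon. We write $O_\infty(f)$ for a tensor each of whose $\bar g$-covariant derivatives, of order zero or more, is bounded by a multiple of $f$. The letter $\mu$ denotes a small positive constant, which may decrease from line to line.

\begin{lemma}\label{lem:expansion}
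Let $g(t)$, $t<T$, be a symmetric Ricci flow with $g(t)=\bar g+O_\infty(\ee^{9\l t/10})$ as $t\to-\infty$. Then there is $\alpha\in\R$ such that
\begin{equation}\label{eq:expansion}
g(t)=\bar g+\alpha\ee^{\l t}h+O_\infty(\ee^{3\l t/2-\mu\varrho})
\end{equation}
on $M\times(-\infty,t_1]$ for every $t_1<T$.
\end{lemma}
\begin{proof}
Put $\l'\doteqdot9\l/10$. The Ricci tensor solves the Lichnerowicz heat equation of $g(t)$, so
\begin{equation}\label{eq:Ric}
\Box|\Ric|\le C|\Rm||\Ric|
\end{equation}
wherever $\Ric\neq0$. Outside a fixed compact set and for very negative $t$, the coefficient $C|\Rm|$ is at most $\l'/4$. There the functions $\ee^{\l't-\mu\varrho}$ and $\ee^{\l't/2}$ are supersolutions. Comparing $|\Ric|$ with $C\ee^{\l't-\mu\varrho}+\e\ee^{\l't/2}$ and letting $\e\to0$, we obtain $|\Ric|\le C\ee^{\l't-\mu\varrho}$. Comparison with $C\ee^{Ct-\mu\varrho}$ extends this bound up to time $t_1$. By interior estimates and integration in time, both $\Ric$ and $g-\bar g$ are $O_\infty(\ee^{\l't-\mu\varrho})$.

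It follows that $\|(\pd_t-\Delta_L)\Ric\|_{L^2}\le C\ee^{2\l't}$. By Corollary \ref{cor:spectrum}, the part of $\Ric$ orthogonal to $h$ is $O(\ee^{2\l't})$ in $L^2$. The coefficient $c$ of $h$ satisfies $\frac{dc}{dt}=\l c+O(\ee^{2\l't})$. Integrating, we find $\alpha$ such that $g-\bar g-\alpha\ee^{\l t}h$ is $O(\ee^{2\l't})$ in $L^2$. This tensor is also $O_\infty(\ee^{\l't-\mu\varrho})$. Since $\frac23\cdot2\l'+\frac13\l'=\frac32\l$, the claim follows from the interpolation inequality $\|\cdot\|_{C^i}\le C\|\cdot\|_{L^2}^{2/3}\|\cdot\|_{C^I}^{1/3}$, valid on balls of a fixed size for $I$ large.
\end{proof}

The construction is now a standard one for unstable manifolds; for $n=2$, compare \cite{Ta}.

\begin{proposition}\label{prop:existence}
There are symmetric ancient Ricci flows $g^\pm$ satisfying \eqref{eq:expansion} with $\alpha=\pm1$. They emerge from $\bar g$ and have positive scalar curvature.
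\end{proposition}
\begin{proof}
The Ricci--DeTurck flow for $\bar g+\psi$ is $\pd_t\psi=\Delta_L\psi+Q(\psi)$, where $Q$ is a sum of terms of the form $\psi*\nabla^2\psi$, $\nabla\psi*\nabla\psi$ and $\Rm*\psi*\psi$, with coefficients depending smoothly on $\psi$. Fix a large $\ell$ and write $\|\cdot\|_\ell$ for the Sobolev norm $H^\ell$. For $\psi,\tilde\psi$ small in $H^\ell$,
\begin{align*}
\|Q(\psi)-Q(\tilde\psi)\|_{\ell-1}\le{}&C(\|\psi\|_\ell+\|\tilde\psi\|_\ell)\|\psi-\tilde\psi\|_{\ell+1}\\
&+C(\|\psi\|_{\ell+1}+\|\tilde\psi\|_{\ell+1})\|\psi-\tilde\psi\|_\ell\,.
\end{align*}
Let $\mathcal X$ be the space of symmetric tensors on $M\times(-\infty,t_0]$ with norm
\[
\|\chi\|_{\mathcal X}^2\doteqdot\sup_{t\le t_0}\ee^{-3\l t}\|\chi\|_\ell^2+\int_{-\infty}^{t_0}\ee^{-3\l t}\|\chi\|_{\ell+1}^2\,dt\,.
\]
By Corollary \ref{cor:spectrum}, $\frac32\l-\Delta_L$ is positive definite, so its powers define the Sobolev norms. The energy inequality in these norms shows that $(\pd_t-\Delta_L)^{-1}$ maps $\ee^{3\l t/2}L^2_tH^{\ell-1}$ to $\mathcal X$, with a bound independent of $t_0$. Hence, for $t_0$ sufficiently negative,
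\[
\chi\mapsto(\pd_t-\Delta_L)^{-1}Q(\pm\ee^{\l t}h+\chi)
\]
is a contraction of the unit ball of $\mathcal X$. By parabolic regularity, its fixed point is $O_\infty(\ee^{3\l t/2})$.

Since $h$ is trace-free and divergence-free, the DeTurck vector field of this solution is also $O_\infty(\ee^{3\l t/2})$. Integrating it from $t=-\infty$ and pulling back gives a symmetric Ricci flow $\bar g\pm\ee^{\l t}h+O_\infty(\ee^{3\l t/2})$, which we extend maximally using \cite{Shi,CZ}. Lemma \ref{lem:expansion} gives \eqref{eq:expansion}, and hence (i) and (ii). Finally, $R\to0$ uniformly as $t\to-\infty$ and $\Box R=2|\Ric|^2$, so $R>0$ by the strong maximum principle.
\end{proof}

\section{Forward behaviour}\label{sec:forward}

Let $g$ be one of the flows $g^\pm$ and let $T\le\infty$ be its maximal time.

\subsection{Monotonicity}

The functions $p$ and $v$ of $\bar g$ are positive and decay only polynomially. By \eqref{eq:expansion}, those of $g$ are positive everywhere for very negative $t$, and positive outside a compact set on each interval $(-\infty,t_1]$ with $t_1<T$. As $p=1$ on the horizon, \eqref{eq:pv} and the strong maximum principle give $p,v>0$ for all $t<T$. Moreover, $y\to1$ at spatial infinity and $\sup y\to1$ as $t\to-\infty$, while \eqref{eq:y} excludes a maximum with $y>1$. Thus
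\begin{equation}\label{eq:signs}
p>0\,,\quad v>0\,,\quad0\le y\le1\,.
\end{equation}

\begin{proposition}\label{prop:monotone}
Along $g^\pm$, all components of $\pm X$ are non-negative.
\end{proposition}
\begin{proof}
The coefficients in \eqref{eq:V} grow polynomially. So \eqref{eq:expansion} implies that $X\to0$ at spatial infinity, uniformly on each $(-\infty,t_1]$, and that
\begin{equation}\label{eq:Xexp}
\pm X=\l\ee^{\l t}\Phi+O(\ee^{3\l t/2})
\end{equation}
uniformly on $M$ as $t\to-\infty$.

Let $\mathbf 1\doteqdot(1,1,1)$ and $\Psi\doteqdot\Phi+\e\mathbf 1$, regarded as time-independent functions on $M$. With respect to $\bar g$, \eqref{eq:linearization} gives
\[
(\Delta+\cL)\Psi=\l\Phi+\e\cL\mathbf1\,,\quad\text{where}\quad\cL\mathbf1=(4nw^2,\,8k-4nw^2,\,4k)\,.
\]
For each $i$, the set where $(\cL\mathbf1)_i\ge\l$ is compact and $\Phi_i$ is positive on it. We may therefore fix $\e>0$ so that $(\Delta+\cL)\Psi\le\frac98\l\Psi$. Since $\Psi\ge\e\mathbf1$, \eqref{eq:expansion} provides $t_0$ such that
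\[
(\Delta+\cL+2X_1)\Psi<\tfrac54\l\Psi
\]
with respect to $g(t)$ for all $t\le t_0$.

Given $\sigma>0$, the function $U\doteqdot\pm X+\sigma\ee^{5\l t/4}\Psi$ then satisfies $\Box U>\cL U+2X_1U$ for $t\le t_0$. It is positive for very negative $t$, by \eqref{eq:Xexp}, and it is positive near spatial infinity. Suppose that some component $U_i$ has a first zero. If $i=1$, the zero is not on the horizon, where $X_1=0$. At the zero we have $\Box U_i\le0$, whereas $(\cL U)_i\ge0$ by \eqref{eq:signs}. (If $i=2$ and $s=0$, the first order term of $\cL$ equals $2\pd_s^2U_2\ge0$.) This is a contradiction, and letting $\sigma\to0$ proves the claim for $t\le t_0$. The same argument with $U=\pm X+\sigma\ee^{Ct}\mathbf1$ proves it on $[t_0,t_1]$ for any $t_1<T$.
\end{proof}

From now on we also regard $p$, $v$ and $b$ as functions of $t$ and $x\doteqdot a^2\in[0,1)$. The first equation in \eqref{eq:X} and the definition of $v$ become
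\begin{equation}\label{eq:x}
4p_{xx}=\frac{nv^2}{p}-\frac1xD\Big(\frac1p\Big)\,,\qquad(\log b)_x=\frac{v}{2p}\,.
\end{equation}
With $\delta\doteqdot\frac1{n-1}$, the corresponding functions for $\bar g$ are
\[
\bar p=(1-x)^{1+\delta}\,,\quad\bar v=2\delta(1-x)^\delta\,,\quad\bar b=\tfrac1{2\delta}(1-x)^{-\delta}\,,
\]
and they satisfy $4\bar p_{xx}=n\bar v^2/\bar p$. Proposition \ref{prop:monotone} says that, along $g^+$, the functions $p$ and $b$ increase in time from $\bar p$ and $\bar b$, while $v$ decreases from $\bar v$. Along $g^-$ the directions are reversed. In both cases $p\not\equiv\bar p$, by \eqref{eq:Xexp}. Finally, evaluating \eqref{eq:X} at the horizon gives
\begin{equation}\label{eq:r}
\frac{dr}{dt}=rX_3|_{s=0}=r(2v-k)|_{s=0}\,.
\end{equation}

\subsection{The expanding solution}

\begin{proposition}\label{prop:plus}
The flow $g^+$ has the properties stated in Theorem \ref{thm:main}\,(1).
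\end{proposition}
\begin{proof}
We first bound the curvature. Since $Dp\ge0$, \eqref{eq:x} shows that $p$ is convex in $x$. It lies above $\bar p$ and has the same values $1$ and $0$ at the endpoints, so
\[
\bar p\le p\le1-x\quad\text{and}\quad-(1+\delta)\le p_x\le0\,.
\]
Together with $0<v\le\bar v$ and $b\ge\bar b$, this bounds
\[
K_{12}=-2pp_x\,,\quad qK_{12}=-2xvp_x\,,\quad K_{23}=-pv\quad\text{and}\quad K_{33}\,.
\]
From $0\le X_3=w_s+zw+qK_{12}-k$ we get $K_{13}\le zw+qK_{12}$, and $R>0$ bounds $K_{13}$ from below. So the curvature is uniformly bounded and $T=\infty$.

Let $p_\infty$ and $v_\infty$ be the monotone limits of $p$ and $v$ as $t\to\infty$. Averaging \eqref{eq:x} over $[t,t+1]$ and letting $t\to\infty$, we find that
\[
4(p_\infty)_{xx}=\frac{nv_\infty^2}{p_\infty}\le\frac{n\bar v^2}{\bar p}=4\bar p_{xx}
\]
in the sense of distributions on $(0,1)$. Thus $p_\infty-\bar p$ is concave. It is also non-negative and not identically zero, so $p_\infty\ge c(1-x)$ for some $c>0$. For every $x<1$, therefore,
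\[
\log\bar b(x)-\lim_{t\to\infty}\log r(t)\le\int_0^x\frac{v_\infty}{2p_\infty}\le\frac\delta c\int_0^1(1-\zeta)^{\delta-1}d\zeta=\frac1c\,.
\]
As $\bar b$ is unbounded, $r(t)\to\infty$. Hence $0\le w\le1/r\to0$ and $v_\infty=0$ on $(0,1)$. It follows that $p_\infty$ is linear, so $p_\infty=1-x$, and the convergence is uniform by Dini's theorem. Since $a_s=p$, we conclude that $a\to\tanh s$ and $b/r\to1$ locally uniformly in $s$. Shi's estimates \cite{Shi} upgrade this to smooth convergence to the product of the cigar with $\R^n$.

It remains to compute the speed of the horizon. By \eqref{eq:y} and $\Box a=-z^2a$,
\[
\Box(y-a)=-2w(y-a)_s-z^2(y-a)-2wp+ky(1-y^2)\,.
\]
Wherever $y>a$, we have $ky(1-y^2)\le ky(1-x)=2y\bar p\bar b/b^2\le2wp$. The function $y-a$ vanishes on the horizon and tends to zero as $s\to\infty$ and as $t\to-\infty$, so the maximum principle gives $y\le a$. That is, $vb\le1$, and $\frac{dr}{dt}\le2$ by \eqref{eq:r}.

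For the opposite bound, consider $J(t)\doteqdot\int_0^\infty(a-y)\,ds\ge0$. By \eqref{eq:expansion}, it is finite and may be differentiated under the integral sign. We have $y\,ds=db$ and
\begin{align*}
\pd_t(a\,ds)&=-(2K_{12}+nK_{13}+nK_{23})\,a\,ds\\
&=\big(2p_s+n(aw)_s+naw^2\big)\,ds\,.
\end{align*}
Since $aw^2\le b_s/b^2$, this yields
\[
\frac{d}{dt}(r-J)=2-n\int_0^\infty aw^2\,ds\ge2-\frac nr\,.
\]
As $r\to\infty$ and $J\ge0$, we obtain $\liminf_{t\to\infty}r(t)/t\ge2$.
\end{proof}

\subsection{The contracting solution}

In this subsection $g=g^-$.

\begin{lemma}\label{lem:finite}
The maximal time $T$ is finite.
\end{lemma}
\begin{proof}
Suppose that $T=\infty$, and let $p_\infty$ and $b_\infty$ be the decreasing limits of $p$ and $b$. We claim that $b_\infty(x_1)>0$ for every $x_1\in(0,1)$. If not, there is a time $t_1$ after which $b^2\le x_1/8$ on $\{x\le x_1\}$. Since
\[
\Box b^2=-2(n-1)-4y^2\le-2\quad\text{and}\quad\Box x=-4p^2\ge-4\,,
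\]
the function $b^2-x/4+t-t_1$ is a subsolution to the heat equation. It is at most $x_1/8$ on the parabolic boundary of $\{x\le x_1,\ t_1\le t\le t_1+x_1/4\}$. But it exceeds $x_1/4$ on the horizon at the final time, which violates the maximum principle.

By the claim and \eqref{eq:x},
\[
\int_{x_1}^{x_2}\frac{\bar v}{2p}\,dx\le\log\frac{\bar b(x_2)}{b_\infty(x_1)}<\infty\quad\text{for}\quad0<x_1<x_2<1\,.
\]
So $1/p$, which increases in time, converges in $L^1_{\mathrm{loc}}(0,1)$. We average the first equation in \eqref{eq:x} over $[t,t+1]$, use $nv^2/p\ge4\bar p_{xx}$, and let $t\to\infty$. This gives $(p_\infty)_{xx}\ge\bar p_{xx}$ in the sense of distributions. Hence $\bar p-p_\infty$ agrees almost everywhere with a concave function which lies between $0$ and $(1-x)^{1+\delta}$. The only such function is zero. Since $p_\infty\le p\le\bar p$, this contradicts $p\not\equiv\bar p$.
\end{proof}

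We analyse the singularity using Hamilton's compactness theorem and the following three results.
\begin{enumerate}
\item[(A)] A complete Ricci flow on a finite time interval, with bounded curvature on compact subintervals and positive initial injectivity radius, is $\kappa$-noncollapsed on bounded scales (Perelman \cite{Pe}; see \cite[Theorem 26.2]{KL}). So its blow-up limits are $\kappa$-noncollapsed on all scales: if $|\Rm|\le\rho^{-2}$ on $B_t(o,\rho)\times[t-\rho^2,t]$, then $\operatorname{vol}B_t(o,\rho)\ge\kappa\rho^{\dim M}$.
\item[(B)] A complete, non-flat, simply connected two dimensional ancient flow with bounded non-negative curvature which is $\kappa$-noncollapsed on all scales is a shrinking round sphere \cite[\S11.3]{Pe}.
\item[(C)] If a complete flow satisfies $|\Rm|\le C/(T-t)$ everywhere and $|\Rm|(o,t)\ge c/(T-t)$ at some point $o$, then every sequence of parabolic blow-ups about $(o,T)$ subconverges to a non-flat gradient shrinking soliton (Enders, M\"uller and Topping \cite[Theorem 1.1]{EMT}).
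\end{enumerate}

\begin{lemma}\label{lem:curvature}
We have $|\Rm|\le Cr^{-2}$. In particular, $r(t)\to0$ as $t\to T$.
\end{lemma}
\begin{proof}
Otherwise there are $t_i\to T$ such that $\Lambda_i\doteqdot\sup_{M\times(-\infty,t_i]}|\Rm|$ satisfies $\Lambda_ir(t_i)^2\to\infty$. Rescale by $\Lambda_i$ about points $(o_i,\tau_i)$, $\tau_i\le t_i$, at which $|\Rm|\ge\Lambda_i/2$. By (A), a subsequence converges to a non-flat, noncollapsed ancient flow with bounded curvature and $R\ge0$.

Up to time $t_i$ we have $b\ge r(t_i)$ and $0\le w\le1/b$. So $w$ and $K_{33}$ tend to zero uniformly after rescaling. The projection onto the directions tangent to $S^n$ has covariant derivative $O(w)$, and therefore converges to a parallel projection with flat image. Thus the universal cover of the limit is $\R^n\times\Sigma^2$, and $\Sigma$ is a sphere by (B). On the other hand, the outward radial geodesics from $o_i$ are rays orthogonal to $S^n$. Their limit lifts to a ray in $\Sigma$, which is impossible.
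\end{proof}

\begin{lemma}\label{lem:typeI}
There is $c>0$ such that $c(T-t)\le r^2\le2(n-1)(T-t)$ for $t$ near $T$.
\end{lemma}
\begin{proof}
By \eqref{eq:r}, $-2(n-1)\le\frac{d}{dt}r^2\le0$. So it suffices to exclude a sequence $t_i\to T$ along which $\frac d{dt}r^2\to0$. By \eqref{eq:constraint} and Proposition \ref{prop:monotone}, $X_3$ is non-positive and non-decreasing in $s$. Along such a sequence, \eqref{eq:r} therefore gives $r^2X_3\to0$ uniformly on $M$.

Rescale so that $t_i$ becomes time $0$ and the horizon has radius $1$ at that time. By Lemma \ref{lem:curvature} and the monotonicity of $r$, the curvature is uniformly bounded for $t\le0$. So a subsequence converges to a symmetric ancient flow on $M$ with bounded curvature, $0\le p\le1$ and $0\le y\le1$. It is noncollapsed by (A).

We claim that $a$ is bounded on this limit. Fix $S>1$. At time $0$ on the rescaled flows, $k\ge(1+S)^{-2}$ on $\{s\le S\}$. For large $i$, \eqref{eq:X} then gives $zq_s\ge k/2$ on this set. Since $p\le1$ and $k\ge w^2$, it follows that
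\[
q_s\ge\tfrac12ka\quad\text{and}\quad(-1/q)_s\ge\tfrac12z\,.
\]
The first inequality bounds $q(1)$ below by a positive constant independent of $i$ and $S$. The second gives $\log a(S)\le\log a(1)+2/q(1)$. So, on the limit, $a$ is bounded at time $0$, and hence at each earlier time.

Now take a further limit, along base points with $s\to\infty$. Since $a$ is monotone and bounded, it becomes constant in space. Either the same is true of $b$, or else $b\to\infty$ and $w\to0$. The new limit is therefore the product of a static circle with either a shrinking $\R\times S^n$ or a flat $\R^{n+1}$. Both are collapsed at the scale $\sqrt{-t}$ as $t\to-\infty$, contradicting (A).
\end{proof}

\begin{proposition}\label{prop:minus}
The flow $g^-$ has the properties stated in Theorem \ref{thm:main}\,(2).
\end{proposition}
\begin{proof}
The three preceding lemmas give $T<\infty$ and $|\Rm|\le C/(T-t)$ near $T$. On the horizon, $K_{33}=r^{-2}\ge c/(T-t)$. By (C), the metrics $(T-t_i)^{-1}g(t_i)$, based at the horizon, subconverge to a gradient shrinking soliton along any sequence $t_i\to T$. By Lemma \ref{lem:typeI}, the limit is a symmetric metric on $M$, and it inherits the bounds $0\le p\le1$ and $0\le y\le1$. Theorem \ref{thm:shrinkers} shows that it is a round cylinder. The radius of the limit flow tends to zero at the singular time, again by Lemma \ref{lem:typeI}, so this cylinder has radius $\sqrt{2(n-1)}$. The limit is thus independent of the sequence.
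\end{proof}

\section{Uniqueness}\label{sec:uniqueness}

In this section $g$ is an arbitrary symmetric ancient flow which emerges from $\bar g$. We extract the backward asymptotics from the linearized equation and then fix the leading coefficient by a time translation. This scheme has been used for extrinsic flows by Choi and Mantoulidis \cite{CM} and by Bourni and Langford \cite{BL}. Here the linearized operator has no spectral gap at zero, so we must first exclude slow convergence.

\subsection{The rate of backward convergence}

\begin{lemma}\label{lem:rate}
After pulling back by a fixed equivariant diffeomorphism, $g$ satisfies \eqref{eq:expansion} for some $\alpha\in\R$.
\end{lemma}
\begin{proof}
By (ii), $1-y^2=b^2K_{33}\to0$ as $s\to\infty$, uniformly in $t\le t_0$. Since $b>0$, this forces $y\to1$ and $b\to\infty$, again uniformly. Together with (i), it follows that the curvature is bounded for $t\le t_0$, and that $f\doteqdot b^{1/2}|\Ric|$ tends to zero uniformly both as $s\to\infty$ and as $t\to-\infty$. So
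\[
N(t)\doteqdot\sup_{M\times(-\infty,t]}f
\]
is attained for each $t\le t_0$. If $N$ vanishes somewhere, then the flow is static, and we are done. So assume that $N>0$.

We compute
\[
\Box b^{-1/2}=\tfrac12\left(n-1-\tfrac12y^2\right)b^{-5/2}\,.
\]
Comparing with \eqref{eq:Ric}, we find that $n-1-\frac12y^2\le Cb^2|\Rm|$ at any point where $N(t)$ is attained. By (ii), such points lie in $\{s\le s_0\}$ for a fixed $s_0$.

Let $t_i\to-\infty$, and let $N(t_i)$ be attained at time $\tau_i\le t_i$. Using the distance $s$ at time $\tau_i$ as radial coordinate, the flows $g(\tau_i+\cdot)$ converge to the static flow $\bar g$. By interior estimates, the tensors $\Ric(\tau_i+\cdot)/N(t_i)$ subconverge to a solution $E$ of $\pd_tE=\Delta_LE$ with $\dv E=\frac12d\tr E$. It satisfies $b^{1/2}|E|\le1$, with equality at some point at time $0$. By Lemma \ref{lem:Liouville},
\[
\sup_Mb^{1/2}|E(t)|=\ee^{\l t}\,.
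\]
If $t_i-\tau_i\ge c>0$ along a subsequence, then this identity and the bound $b^{1/2}|E|\le1$ both hold up to time $c$, which is absurd. So $t_i-\tau_i\to0$.

The same applies to the sequence $t_i-1$. Thus $N(t_i-1)$ is attained in $\{s\le s_0\}$ at a time $\tau_i-1+o(1)$, and we conclude that
\[
\limsup_{t\to-\infty}\frac{N(t-1)}{N(t)}\le\ee^{-\l}\,.
\]
Hence $|\Ric|\le C\ee^{9\l t/10}$, and interior estimates give the same bound for its derivatives. So $g(t)$ converges at this rate, with all derivatives, as $t\to-\infty$. By (i), the limit is $\bar g$ up to an equivariant diffeomorphism, and Lemma \ref{lem:expansion} applies.
\end{proof}

\subsection{Uniqueness}

It remains to show that $\alpha$ determines the flow. We use an energy argument in the manner of Kotschwar \cite{Kot}, which needs no choice of gauge.

\begin{proposition}\label{prop:uniqueness}
Up to diffeomorphism and time translation, $g$ is one of $\bar g$, $g^+$ and $g^-$.
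\end{proposition}
\begin{proof}
By Lemma \ref{lem:rate} and a time translation, we may assume that \eqref{eq:expansion} holds with $\alpha\in\{0,1,-1\}$. Let $\tilde g$ be the corresponding flow among $\bar g$, $g^+$ and $g^-$, and set
\[
G\doteqdot g-\tilde g\,,\qquad E\doteqdot\Ric_g-\Ric_{\tilde g}\,.
\]
Both tensors are $O_\infty(\ee^{3\l t/2-\mu\varrho})$. They satisfy $\pd_tG=-2E$ and
\[
\pd_tE=\Delta_LE+(\Delta_{L,g}-\Delta_L)E+(\Delta_{L,g}-\Delta_{L,\tilde g})\Ric_{\tilde g}\,.
\]
The last two terms are linear second order operators applied to $E$ and $G$, with coefficients which are $O_\infty(\ee^{\l t})$. We pair the equation with $E$ in $L^2(\bar g)$ and integrate by parts once. Since $\Lambda\doteqdot\frac54\l$ lies above the spectrum of $\Delta_L$, we obtain
\[
\frac d{dt}\big(\ee^{-2\Lambda t}\|E\|_0^2\big)\le\ee^{-2\Lambda t}\Big(-c\|E\|_1^2+C\ee^{\l t}\big(\|E\|_1^2+\|G\|_1^2\big)\Big)\,.
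\]
The integral $I\doteqdot\int_{-\infty}^{t_1}\ee^{-2\Lambda t}\|E\|_1^2\,dt$ is finite, because $\Lambda<\frac32\l$. From $G=-2\int_{-\infty}^tE$ and Young's convolution inequality,
\[
\int_{-\infty}^{t_1}\ee^{-2\Lambda t}\|G\|_1^2\,dt\le4\Lambda^{-2}I\,.
\]
Integrating the differential inequality now gives $cI\le C\ee^{\l t_1}I$. So $I=0$ for very negative $t_1$, and $g=\tilde g$ up to time $t_1$. The two flows agree afterwards by the uniqueness of complete Ricci flows with bounded curvature \cite{CZ}.
\end{proof}

\section{Supplement: rigidity of shrinkers}\label{sec:shrinkers}

This section is independent of the preceding ones, apart from notation. Consider a symmetric metric with $\Ric+\nabla^2f=\frac12g$. Averaging over the group, we may assume that $f$ is symmetric. In terms of $\omega\doteqdot ab^n\ee^{-f}$ and $\xi\doteqdot\omega'/\omega=H-f'$, the soliton equation reads
\begin{equation}\label{eq:soliton}
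z'+\xi z=-\tfrac12\,,\quad w'+\xi w=k-\tfrac12\,,\quad\xi'=-z^2-nw^2-\tfrac12\,.
\end{equation}
By the last equation, $\omega$ has Gaussian decay as $s\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm:shrinkers}]
The function $\omega z$ is non-negative and strictly decreasing, so $z>0$. Next, $W\doteqdot z^2q'=(k-\frac12)z+\frac12w$ is bounded for $s\ge1$ and satisfies
\[
(\omega W)'=-2kzw\,\omega\le0\,.
\]
Since $\omega W\to0$ at infinity, $W\ge0$. That is, $q$ is non-decreasing.

Differentiating $y=bw$ twice and using \eqref{eq:soliton}, we find that
\begin{equation}\label{eq:ysoliton}
(\omega b^{-2}y')'=\omega b^{-4}\,\Gamma y\,,\quad\text{where}\quad\Gamma\doteqdot b^2z^2-(n-1)(1-y^2)\,.
\end{equation}
Suppose that $y\not\equiv0$. Being a non-negative solution of this linear equation, $y$ is then positive for $s>0$, and
\[
\Gamma=y^2(q^{-2}+n-1)-(n-1)\,.
\]

We claim that $y'\ge0$. If not, let $(s_0,s_1)$ be a maximal interval on which $y'<0$. As $y(0)=0$, we have $s_0>0$ and $y'(s_0)=0$, so $\Gamma(s_0)\le0$ by \eqref{eq:ysoliton}. On $(s_0,s_1)$ the function $\Gamma$ is strictly decreasing, hence negative. So $\omega b^{-2}y'$ is negative and decreasing there. This forces $s_1=\infty$ and $y'\to-\infty$, contradicting $y\ge0$.

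Now consider $F\doteqdot by$. By \eqref{eq:soliton}, $F'+\xi F=n-1-\frac12b^2+2y^2$, and hence
\[
F''+\xi F'=\left(z^2+nw^2-\tfrac12\right)F+4yy'\,,\qquad a''+\xi a'=\left(z^2-\tfrac12\right)a\,.
\]
Therefore
\[
\big(\omega a^2(F/a)'\big)'=\omega a\,(nw^2F+4yy')>0\,.
\]
The quantity being differentiated vanishes at $s=0$, so $(F/a)'\ge c/(\omega a^2)$ for $s\ge1$. This is incompatible with the Gaussian decay of $\omega$, since $a\le s$ and $F/a\le b/a(1)$ grows at most linearly.

We conclude that $y\equiv0$. Then \eqref{eq:soliton} gives $k=\frac12$ and $(\omega a^{-2}p')'=0$. As $p$ is bounded and $a^2/\omega\to\infty$, we must have $p'\equiv0$. So $a=s$ and $b^2=2(n-1)$, which is the round cylinder.
\end{proof}

\end{document}
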